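\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
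\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}

\title{On Manin's Conjecture for singular quartic del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Manin--Peyre conjecture, with equidistribution, for every singular quartic del Pezzo surface over every number field, other than the Ch\^atelet surfaces of Picard rank two. With Woo's theorem on Ch\^atelet surfaces, this gives Manin's asymptotic formula for all singular quartic del Pezzo surfaces over $\Q$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

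Let $k$ be a number field, and let $V\subset\bP^4_k$ be a normal intersection of two quadrics which is singular but is not a cone. This is a singular quartic del Pezzo surface. Its minimal resolution $X$ has big and nef anticanonical class, with $K_X^2=4$. Our aim is to count rational points of bounded height on these surfaces, for all singularity types and all ground fields at once.

Over $\bar k$ there are fifteen types, distinguished by their singularities and their lines, and most of them have several forms over $k$ (see Coray and Tsfasman \cite{CorayTsfasman}). A general singular intersection of two quadrics has a single node, and is said to have type $A_1$. The Ch\^atelet surfaces $x^2+\Delta y^2=f(z)$, with $f$ separable of degree $3$ or $4$, are the surfaces of type $2A_1$ with eight lines whose two nodes are conjugate.

We begin with the conjecture. Let $U\subset X$ be the complement of the curves of negative self-intersection over $\bar k$, and let $\rho$ be the rank of $\Pic X$. An adelic metric on $-K_X$ defines a height $H$ and a Tamagawa measure $\tau$ on $X(\A_k)$. Logarithmic heights for a basis of $\Pic X$ give a map $\bh:X(k)\to(\Pic X)_\R^\vee$. Put
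$$\calN=\{y\in(\Pic X)^\vee_\R:\ y(-K_X)=1,\ y(D)\geq0\text{ for all effective }D\}.$$
We give this polytope the measure $dy$ whose product with $d(y(-K_X))$ assigns covolume one to $(\Pic X)^\vee$. Let $\alpha(X)$ be the volume of $\calN$ and let $\beta(X)=\#(\Br X/\Br k)$.

\begin{conjecture}[Manin \cite{FMT}, Peyre \cite{Peyre}]\label{conj}
Assume that $X(k)\neq\emptyset$. Then as $B\to\infty$,
$$\#\{x\in U(k):H(x)\leq B\}\sim\alpha(X)\beta(X)\,\tau\big(X(\A_k)^{\Br}\big)\,B(\log B)^{\rho-1}.$$
\end{conjecture}

Four of the fifteen types are accessible to harmonic analysis: the three toric types \cite{BT} and type $D_5$ \cite{CLT}. The others have been studied one at a time, mostly through universal torsors, and Browning \cite{BrowningSurvey} lists even the split surfaces over $\Q$ as an open challenge. Over $\Q$ there are results for surfaces of type $D_4$ by de la Bret\`eche and Browning \cite{BB2} and by Derenthal and Tschinkel \cite{DT}, of type $A_4$ by Browning and Derenthal \cite{BD}, and of type $A_3+A_1$ by Derenthal \cite{Derenthal}. Le Boudec \cite{LB1,LB2} treated split surfaces of types $3A_1$, $A_2+A_1$, and $A_3$ with four lines, and Loughran \cite{Loughran} treated a split surface of type $2A_1$ with eight lines. Derenthal and Frei \cite{DF} added type $A_3$ with five lines and reached imaginary quadratic fields. For type $A_3+A_1$, Frei and Pieropan \cite{FP} and Derenthal and Pieropan \cite{DP} reached arbitrary number fields. Ch\^atelet surfaces over $\Q$ were settled by Woo \cite{Woo}, following work on the case $\Delta=1$ in \cite{BBP,BTen} and elsewhere. We know of no asymptotic formula in the literature for any surface of type $A_1$, of type $A_2$, or of type $2A_1$ with nine lines.

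\begin{thm}\label{thm:main}
Let $X$ be the minimal resolution of a singular quartic del Pezzo surface over a number field $k$, with $X(k)\neq\emptyset$. Assume that $X$ is not a Ch\^atelet surface with $\rho=2$. Then Conjecture \ref{conj} holds for every adelic metric. Moreover, for all continuous functions $\varphi$ on $X(\A_k)$ and $\psi$ on $(\Pic X)^\vee_\R$,
$$\sum_{\substack{x\in U(k)\\ H(x)\leq B}}\varphi(x)\,\psi\Big(\frac{\bh(x)}{\log B}\Big)=\Big(\beta(X)\int_{X(\A_k)^{\Br}}\varphi\,d\tau\int_\calN\psi\,dy+o(1)\Big)B(\log B)^{\rho-1}.$$
\end{thm}

\begin{corollary}\label{cor:main}
For every singular quartic del Pezzo surface over $\Q$ with $X(\Q)\neq\emptyset$, there are an anticanonical height $H$ and a constant $c>0$ such that
$$\#\{x\in U(\Q):H(x)\leq B\}\sim cB(\log B)^{\rho-1}.$$
\end{corollary}

\begin{remark}
The theorem covers every form of fourteen of the fifteen types, and every surface with a $k$-rational singular point. Our method does not reach the excluded surfaces, for the reason given in Remark \ref{rem:barrier}. For these the corollary rests on \cite{Woo}, which uses one particular height and identifies the constant only in a special case. We make no claim about error terms.
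\end{remark}

Let us describe the three ingredients of the proof and their origins.

The first is a reduction of all types and all Galois actions to two counting problems. Either $X$ has two conic fibrations, possibly equal, whose classes sum to at most $-K_X$, or $X$ is the blow-up of a non-split quadric in four distinct points. The use of two complementary fibrations goes back to Salberger and to de la Bret\`eche and Browning \cite{BB4}, who treated one smooth quartic surface. The interpretation of such a splitting as a subdivision of $\calN$, with negligible walls, appears in the work of Heath-Brown and Loughran \cite{HBL} on quintic surfaces. They follow Peyre \cite{PeyreAll}, whose viewpoint also predicts the factor $\int_\calN\psi$ in the theorem.

The second is a uniform way of counting on the fibres, even when the singular fibres are long or non-reduced. We cut each conic into pieces indexed by components of its regular models, and each piece is a lattice problem of rank two. A very short vector in one of these lattices is a rational point of small height on $X$. The error terms are therefore controlled by the upper bound in Manin's conjecture for $X$ itself.

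The third is an asymptotic formula for the sum of the Tamagawa numbers of the fibres. Frei, Loughran and Sofos \cite{FLS} and Browning and Sofos \cite{BS} bounded such sums when all singular fibres are pairs of lines. We use lattices as in Daniel's work on the divisor problem for binary quartic forms \cite{Daniel}. As in that work, a spare logarithm in the main term absorbs the moduli at the edge of the level of distribution. The main term is kept as an adelic integral, so Peyre's constant appears without computing any polytope volume.

\section{Outline}

This section is informal and is not used in the proofs.

Suppose that $\pi:X\to\bP^1$ is a conic fibration with fibre class $F$. A soluble fibre $X_t$ should contain about $B/H(t)^2$ points of height at most $B$. We can hope to count these when $H(t)^2$ is smaller than $B$, that is, on the part of $\calN$ where $y(F)<1/2$. If $-K_X-F-F'$ is effective for a second fibre class $F'$, the two parts cover $\calN$ up to a null set.

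On $X_t$ we fix the order of contact of a point with every component of every singular fibre, at every good prime. This determines $\bh(x)$, and leaves us to count primitive vectors in a few lattices. The count is accurate unless a lattice has a very short vector. If that vector gives a point of $U$, the point has small height, and there are few such points. If it gives a point on a negative curve $C$, its length is governed by $y(C)$, which is positive in the interior of $\calN$.

We then sum the main terms over $t$. A singular fibre with $n$ components contributes a weight resembling a divisor function with $n$ factors. We let one factor vary freely and treat the others as a modulus. For $H(t)\approx T$ this modulus has size at most about $T^{(n-1)/2}$. Since $K_X^2=4$, the numbers $n-1$ sum to four. So the total modulus is at most about $T^2$, which is the number of values of $t$. The main term has size $T^2(\log T)^{\rho-2}$, and for $\rho\geq3$ the moduli close to $T^2$ contribute $O(T^2(\log T)^{\rho-3+\varepsilon})$.

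If $X$ has no conic fibration, it is a blow-up of the Weil restriction of $\bP^1$ from a quadratic field $k'$. We then count points of $\bP^1(k')$ in residue classes, and short vectors are controlled in the same way.

\section{Background and notation}

\subsection{Notation}\label{subsec:notation}

\begin{itemize}
\item $\Gamma$ is the absolute Galois group of $k$. Absolute values are normalised by Haar measure, and heights are relative to $k$.
\item Except in the last step of \S\ref{subsec:proof}, the metric on $-K_X$ is the maximum norm for a fixed basis of $H^0(X,-K_X)$.
\item $S$ is any sufficiently large finite set of places. It contains the archimedean places, those above $2$, and those of norm less than $40$. The $S$-integers of $k$, and of the field $k'$ below, are principal. Outside $S$, all our varieties, curves, morphisms, sections and Brauer classes have good reduction.
\item For $v\notin S$, the prime ideal is $\fp$ and its norm is $q$. Ideals are ideals of $S$-integers, $N$ is the absolute norm, and $d(\fa)$ is the number of divisors.
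\item Haar measures give volume one to $\calO_v$ for $v\notin S$, and to $k_S/\calO_S$.
\item A star denotes the leading coefficient of a partial zeta or $L$-function at $1$. We put
$$c_k=\frac{\zeta_S^*(1)}{2\zeta_S(2)},\qquad\tau_S=\prod_{v\in S}\tau_v,\qquad\tau^S=L_S^*(1,\Pic\bar X)\prod_{v\notin S}\frac{\tau_v(X(k_v))}{L_v(1,\Pic\bar X)}.$$
The image of $\tau$ on $X(k_S)$ is $\tau^S\tau_S$. The set $X(\A_k)^{\Br}$ is the preimage of a set $X(k_S)^{\Br}$.
\item $\omega$ is a non-negative Lipschitz function with compact support in $(0,\infty)$.
\item Implied constants may depend on $X$, $S$, $\varepsilon$ and fixed test functions.
\end{itemize}

\subsection{Lattices over number fields}

For $\xi=(\xi_0,\xi_1)\in k_S^2$ let $\|\xi\|=\prod_{v\in S}\max(|\xi_0|_v,|\xi_1|_v)$. Points $t\in\bP^1(k)$ correspond to primitive $\xi\in\calO_S^2$ modulo units, and $H(t)=\|\xi\|$. The elements of norm one in $k_S^\times/\calO_S^\times$ have volume $\zeta^*_S(1)$. Hence
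\begin{equation}\label{eq:polar}
\frac1{\zeta_S(2)}\int_{k_S^2/\calO_S^\times}f([\xi],\|\xi\|^2)\,d\xi=c_k\int_{\bP^1(k_S)}\int_0^\infty f(t,R)\,dR\,d\tau_{\bP^1}(t).
\end{equation}
The same holds for any other metric on $\calO(2)$ in place of $\|\xi\|^2$, with the corresponding measure $\tau_{\bP^1}$.

A \emph{lattice} is a module $\Lambda=g\calO_S^2$ with $g\in\mathrm{GL}_2(k_S)$. We write
$$A=|\det g|_S^{-1},\qquad\ell=\min_{0\neq\xi\in\Lambda}\|\xi\|.$$
Minkowski's theory over number fields (see \cite{BV}) gives a basis $\bb_1,\bb_2$ with $\|\bb_1\|=\ell\ll\|\bb_2\|\asymp(A\ell)^{-1}$. Every vector of $\Lambda$ off the line $k\bb_1$ has norm $\gg(A\ell)^{-1}$. If $A\ell\gg1$, then scaling the basis by units gives a fundamental domain of diameter $O((A\ell)^{-c})$, for some $c>0$. We also recall that an ideal of norm $D$ has $O(R/D)$ non-zero elements in a box of volume $R$ centred at the origin of $k_S$.

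A \emph{weight} is an $\calO_S^\times$-invariant function $\Phi$ on $k_S^2$ supported where $\|\xi\|\asymp1$. We write $\|\Phi\|$ for its supremum plus its Lipschitz constant on a fixed large compact set.

\begin{lemma}\label{lem:lattice}
\textup{(i)} The non-zero $\xi\in\Lambda$ with $\|\xi\|\ll1$ span $O(1+A)$ lines.

\textup{(ii)} Suppose that $A\ell\geq1$, and that at each of $r$ primes $\fp$ some $j_\fp\leq6$ lines of $\Lambda/\fp\Lambda$ are forbidden. The sum of $\Phi(\xi)$ over primitive $\xi\in\Lambda/\calO_S^\times$ avoiding these lines is
$$\frac A{\zeta_S(2)}\prod_\fp\Big(1-\frac{j_\fp}{q+1}\Big)\int_{k_S^2/\calO_S^\times}\Phi+O\big(12^r\|\Phi\|A(A\ell)^{-c_0}\big),$$
where $c_0\in(0,1/2)$ depends only on $k$ and $S$.
\end{lemma}

\begin{proof}
(i) If $A\ell$ is small, only $k\bb_1$ occurs. Otherwise $\Lambda$ has a bounded fundamental domain, and each line has a representative in a fixed compact set.

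(ii) A Lipschitz partition of unity for $\calO_S^\times$ lets us sum over $\Lambda$ instead, with $\Phi$ supported in a fixed compact set $\Omega$. We claim that if $A\ell\gg1$, then every sublattice $\Lambda'$ of index $D$ satisfies
\begin{equation}\label{eq:sublattice}
\sum_{\xi\in\Lambda'\setminus k\bb_1}\Phi(\xi)=\frac AD\int\Phi+O\big(\|\Phi\|A(A\ell)^{-c_0}\big).
\end{equation}
For $D\leq(A\ell)^{1/2}$ this is a Riemann sum, and $k\bb_1$ accounts for $O(1/\ell)$ points of $\Omega$. For larger $D$, the lattice $\Lambda'$ has $O(A/D)$ points in $\Omega$ off its own shortest line. If that line is not $k\bb_1$, it carries $O(A\ell)$ points of $\Omega$, and $A\ell\ll1/\ell$. This proves the claim.

At each of the $r$ primes, the condition on $\xi$ has indicator function $1-\sum\one_{\Lambda_i}+(j_\fp-1)\one_{\fp\Lambda}$, where the $\Lambda_i$ are the preimages of the forbidden lines. At the other primes we use M\"obius inversion over the lattices $\fa\Lambda$, which have invariants $A/N\fa^2$ and $\ell N\fa$. For $N\fa\ll A\ell$ we apply \eqref{eq:sublattice} to $\fa\Lambda$, and the errors form a convergent series. For larger $\fa$ there are no points off $k\bb_1$, and the missing main terms total $O(12^r\|\Phi\|/\ell)$.
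\end{proof}

The vectors lying over a residue class in $\bP^1(\calO_S/\fa)$ are the primitive vectors of a lattice of index $N\fa$ that avoid one line at each prime of $\fa$. In this case (ii) produces the expected density $\varrho(\fa)=1/\#\bP^1(\calO_S/\fa)$.

\subsection{Conic classes and quadrics}

We use the following standard facts (see \cite[Chapter 8]{Dolgachev} and \cite{DJT}). The negative curves on $\bar X$ are $(-1)$-curves and $(-2)$-curves, and they generate the effective cone. With the opposite of the intersection form, $K_X^\perp$ is the root lattice $D_5$, with roots $\pm\epsilon_i\pm\epsilon_j$. The group $\Gamma$ acts by signed permutations with an even number of sign changes. The $(-2)$-curves form a $\Gamma$-stable base of a root subsystem $\mathcal R\neq\emptyset$.

The ten conic classes are $F_\epsilon=-K_X/2-\epsilon$, for $\epsilon\in\{\pm\epsilon_1,\dots,\pm\epsilon_5\}$. Each has intersection at most one with every negative curve. The class $F_\epsilon$ defines a conic fibration exactly when $\epsilon$ is dominant for $\mathcal R$. If $\epsilon$ is also fixed by $\Gamma$, the fibration is defined over $k$ and has base $\bP^1$, because $X(k)\ne\emptyset$.

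\begin{lemma}\label{lem:dichotomy}
Under the hypotheses of Theorem \ref{thm:main}, one of the following holds.

\textup{(C)} We have $\rho\geq3$, and there are conic fibrations over $k$ with classes $F,F'$, possibly equal, such that $-K_X-F-F'$ is a non-negative combination of $(-2)$-curves.

\textup{(Q)} $X$ is the blow-up of the quadric $Y=\mathrm{Res}_{k'/k}\bP^1$ in a reduced subscheme $Z$ of degree four, where $k'/k$ is a quadratic field extension. If $M$ is the hyperplane class of $Y$ and $E$ is the exceptional divisor, then $M-E$ is a positive rational combination of $(-2)$-curves. A $k$-point of $Z$ shares no line of $\bar Y$ with another point of $Z$.
\end{lemma}

\begin{proof}
The system $\mathcal R$ partitions $\{1,\dots,5\}$ into blocks. After changing signs and relabelling, a block has type $A_n$ on $n+1$ indices, with dominant vectors $\epsilon_1$ and $-\epsilon_{n+1}$, or type $D_n$ on $n\geq2$ indices, with the single dominant vector $\epsilon_1$.

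Suppose that some $\epsilon$ is fixed by $\Gamma$. The unique dominant vectors in the Weyl orbits of $\epsilon$ and $-\epsilon$ under $W(\mathcal R)$ are then fixed. They exceed $\pm\epsilon$ by non-negative sums of simple roots, so they give $F$ and $F'$ as in (C). If $\rho=2$, the sum of the positive roots is a multiple of $\epsilon$. This forces $\mathcal R=D_2$, with its two simple roots conjugate. Then $X$ is a conic bundle with four singular fibres and two disjoint conjugate sections. Completing the square with respect to these sections exhibits $X$ as a Ch\^atelet surface, which is excluded.

Suppose now that no $\epsilon$ is fixed. Then no block of type $D_n$ is $\Gamma$-stable. If there is a block $A_3$, or if there are two blocks $A_1$, then $\Gamma$ permutes four orthogonal vectors $\pm\epsilon_i$, so it fixes the fifth by parity. Reversing a block $A_n$ changes $n+1$ signs. So a block $A_4$ cannot be reversed, nor can a block $A_2$ accompanied by a block $A_1$; in both cases $\epsilon_1$ would be fixed. Hence $\mathcal R$ is $A_1$, $A_2$ or $2D_2$.

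In these three cases the non-trivial blocks contain exactly two dominant vectors $\epsilon,\epsilon'$. They are orthogonal and are swapped by $\Gamma$. Their sum is a positive combination of the simple roots and pairs positively with each of them. So the two fibrations give a birational morphism $\bar X\to\bP^1\times\bP^1$ which contracts no $(-2)$-curve. It is therefore the blow-up of four distinct points, and it descends to $X\to Y$. We have $M=F_\epsilon+F_{\epsilon'}$ and $M-E=-K_X-M=\epsilon+\epsilon'$.

A $\Gamma$-stable pair of points of $Z$ would give a fixed conic class. So if $Z$ has a $k$-point, the other three points are conjugate. If the $k$-point shared a line with one of them, it would share a line with each. One of its two lines would then contain three points of $Z$ and give a $(-3)$-curve, which is impossible.
\end{proof}

\subsection{Local structure of a conic fibration}\label{subsec:local}

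Let $\pi:X\to\bP^1$ be one of the fibrations in case (C). Let $P_i$ be the closed points with singular fibre, with residue fields $K_i$ of degrees $f_i$. If a geometric fibre over $P_i$ has $n_i$ components, then
\begin{equation}\label{eq:four}
\sum_if_i(n_i-1)=4.
\end{equation}
Such a fibre has one of two shapes. In \emph{type A} it is a chain of components of multiplicity one. In \emph{type D} it consists of two disjoint components of multiplicity one, attached to one end of a chain of components of multiplicity two. We write $m_G$ for the multiplicity of a component $G$.

The Galois group of $K_i$ acts on the components through a character $\chi_i$ of order at most two. The fibre is \emph{split} if some component of multiplicity one is fixed, and we then let $E_i^0$ be such a component. Otherwise we let $E_i^0$ be the union of the two ends of multiplicity one. Let $\calE$ be the set of $k$-irreducible components of singular fibres other than the $E_i^0$, and let $\rho_i$ of them lie over $P_i$. Then $\#\calE=\sum\rho_i=\rho-2$.

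Let $L_i$ be a linear form over $K_i$ defining $P_i$. For $t=[\xi]$ with $\xi\in\calO_S^2$ primitive, let $\fn_i(t)$ be the ideal generated by $L_i(\xi)$. Then
$$N\fn_i(t)=\delta_i(t)H(t)^{f_i},\qquad\delta_i(t)=\prod_{v\in S}\delta_{i,v}(t),\qquad\delta_{i,v}(t)=\frac{|N_{K_i/k}L_i(\xi)|_v}{\max(|\xi_0|_v,|\xi_1|_v)^{f_i}}.$$
We put $\delta=\prod_i\delta_i$ and introduce the integrable function
$$w(t)=\prod_{i\text{ of type A}}\delta_i(t)^{-1/4}\prod_{i\text{ of type D}}\delta_i(t)^{-3/4}$$
on $\bP^1(k_S)$. From now on $t$ always denotes a point with smooth fibre.

The metrics on $-K_X$ and $-K_{\bP^1}$ induce a metric on the tangent bundle of $X_t$, and hence measures $\tau_{t,v}$ with $\tau_v=\int\tau_{t,v}\,d\tau_{\bP^1}(t)$. Suppose that $X_t$ is identified with $\bP^1$ over $k_v$. The metric is then given by a function $h_v(\xi)$, a constant multiple of the largest absolute value of five binary quadratic forms, and $\tau_{t,v}=dz/h_v(z,1)$. For a rational point $x=[\xi]$ of $X_t$ we have $H(x)=H(t)^2\prod_vh_v(\xi)$.

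Let $v\notin S$. At most one prime $\fP$ above $v$ divides some $\fn_i(t)$, and it has degree one. Let $n\geq0$ be its exponent. A point of $X_t(k_v)$ has a contact order $e_G\geq0$ with each geometric component $G$ of the corresponding singular fibre, and $\sum m_Ge_G=n$. Put
$$\nu(e)=q^{\sum(m_G-1)e_G}.$$

\begin{lemma}\label{lem:cells}
\textup{(i)} The set $X_t(k_v)$ is a disjoint union of $O(n+1)$ subsets, called \emph{cells}, with a single cell if $n=0$. A cell consists of the primitive vectors of an $\calO_v$-lattice $\Lambda_v\subset k_v^2$ that avoid $j\leq6$ lines of $\Lambda_v/\fp\Lambda_v$. The vector $e$ is constant on it. In a basis of $\Lambda_v$ we have $h_v\leq\nu(e)^{-1}$ on $\Lambda_v$, with equality on the cell.

\textup{(ii)} Give a cell the mass $\sigma=\nu(e)(1-j/(q+1))$, which is its $\tau_{t,v}$-measure divided by $1+1/q$. Let $n\geq1$ and $\sum m_Ge_G=n$. The cells with vector $e$ have total mass zero unless $e$ is Frobenius-invariant and is supported on one component, or on two that meet. In that case their total mass is
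$$\kappa\,\nu(e)\,\big(1+\theta\,\mathrm{sgn}(t)\big),\qquad\kappa=1+O(1/q),\quad|\theta|\leq1.$$
Here $\mathrm{sgn}(t)=\pm1$ is the quadratic character of the unit part of a local parameter at $P_i$. The numbers $\kappa$ and $\theta$ depend only on $\fP$ and the support of $e$. We have $\theta=0$ unless $n_i\geq4$ and all components in the support have multiplicity two.
\end{lemma}

\begin{proof}
The case $n=0$ is that of good reduction. Let $n\geq1$, and let $s$ be the local parameter. On the smooth model of $X$, the singular fibre has normal crossings. So $s$ is \'etale locally a unit times $x_1^{m}$ or $x_1^mx_2^{m'}$, with exponents prime to $q$.

The closure of $X_t$ therefore has toric singularities. Normalise it and take the minimal resolution. Each component is replaced by a cover of degree at most two, and chains of length $O(n)$ are inserted at the nodes. In the new special fibre each component meets at most six others. We define a cell to be the set of points specialising to a given component, whenever this set is non-empty. Such a component has multiplicity one. Contracting all the others gives a smooth model $\bP(\Lambda_v)$, and the nodes become the forbidden lines. The divisors $G$ pull back to vertical divisors, so $e$ is constant on the cell.

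The measure $\tau_{t,v}$ comes from $dx_1\wedge dx_2/ds$. This form is $x_1/s$, respectively $x_1x_2/s$, times a generator of the relative logarithmic differentials, and toric modifications preserve such generators. Hence $h_v=\nu(e)^{-1}$ on the cell. A binary quadratic form attains its maximum over $\Lambda_v$ outside at most two lines. So the maximum of $h_v$ is attained on the cell, and (i) follows.

For (ii), the conditions on $e$ are clearly necessary. When they hold, the points of $X(k_v)$ with vector $e$ have measure $(1+O(1/q))q^{-\sum e_G}$, where the first factor depends only on the support. The values of $t$ with exponent $n$ have measure $(1-1/q)q^{-n}$. By the local equation, the measure on each residue disc pushes forward to a uniform measure on these $t$ if some multiplicity is one. Otherwise it pushes forward to a uniform measure on the $t$ with one value of $\mathrm{sgn}(t)$. This gives the formula.

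Finally, let the fibre have type D and $n_i=3$, and let $e$ be supported on the middle component. Over this component the normalisation is a double cover branched at two points. So there is one cell, and $j$ does not depend on $t$. Hence $\theta=0$.
\end{proof}

For $t\in\bP^1(k)$, a \emph{global cell} $\fc$ over $t$ is a choice of a cell at every $v\notin S$. There are $O(H(t)^\varepsilon)$ of these. Let $\nu(\fc)$ and $\sigma(\fc)$ be the products of the local quantities, and put
$$\sigma^+(\fc)=\sigma(\fc)\prod_{v:\,n>0}\Big(1+\frac7q\Big)\geq\nu(\fc)\geq1,\qquad\lambda_E(\fc)=\sum_{v\notin S}\log q\sum_{G\subset E}e_G\quad(E\in\calE).$$
Suppose that $X_t(k)\neq\emptyset$. Since $\calO_S$ is principal, we may identify $X_t$ with $\bP^1$ so that $\Lambda_v=\calO_v^2$ for all $v\notin S$. Then every primitive $\xi\in\calO_S^2$ satisfies
\begin{equation}\label{eq:cellheight}
H([\xi])\leq\frac{H(t)^2}{\nu(\fc)}\prod_{v\in S}h_v(\xi),\qquad\text{with equality if }[\xi]\in\fc.
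\end{equation}

\section{Upper bounds}\label{sec:upper}

We start with case (Q). Let $E_1,\dots,E_{\rho-1}$ be the $k$-irreducible components of $E$. They lie over closed points $Z_i$, with residue fields $K_i$. A point $x\in X(k)\setminus E$ is represented by a primitive vector $z$ over $k'$, and $H_Y(x)=\|z\|^2$ is an anticanonical height on $Y$.

Let $\fd_i(x)$ be the ideal of $K_i$ modulo which $x$ meets $Z_i$, and let $\fd(x)=(\fd_i(x))_i$. We only consider tuples supported on primes of degree one, with at most one prime above each $v$. For such a tuple $\fd$, of total norm $D$, the condition $\fd\mid\fd(x)$ confines $z$ to a lattice of index $D^2$.

The quotient of the two anticanonical metrics is a metric on $\calO(E)$. Let $\delta_v$ be the norm of the canonical section. It is comparable to the $v$-adic distance to $Z$. With $\delta=\prod_{v\in S}\delta_v$ we have
\begin{equation}\label{eq:blowup}
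H(x)=\frac{H_Y(x)\delta(x)}{N\fd(x)},\qquad\tau_v=\delta_v^{-1}\tau_{Y,v}.
\end{equation}
By the property of $M-E$ in Lemma \ref{lem:dichotomy}, points off the $(-2)$-curves satisfy
\begin{equation}\label{eq:ME}
N\fd(x)/\delta(x)\ll H_Y(x)^{1/2},\qquad\text{and hence}\qquad N\fd(x)/\delta(x)\ll H(x).
\end{equation}

\begin{lemma}\label{lem:upperQ}
Fix $\fd$ of norm $D$ and numbers $\Delta_v$, for $v\in S$, with product $\Delta$. There are $O(B\Delta/D)$ points $x\in U(k)$ with $H(x)\leq B$, $\fd(x)=\fd$ and $\delta_v(x)\asymp\Delta_v$.
\end{lemma}

\begin{proof}
We have $\|z\|^2\ll BD/\Delta$, and $[z]$ lies in $O(1)$ products of balls of measure $O(\Delta^2)$. Lemma \ref{lem:lattice}(i) over $k'$ gives $O(1+B\Delta/D)$ points. By \eqref{eq:ME} there are none unless $B\Delta/D\gg1$.
\end{proof}

The other two lemmas concern case (C).

\begin{lemma}\label{lem:upperC}
If $H(t)^2\ll B$, a global cell $\fc$ over $t$ contains $O(w(t)\sigma^+(\fc)B/H(t)^2)$ rational points of height at most $B$.
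\end{lemma}

\begin{proof}
Let $v\in S$. The relative anticanonical model of $X$ is a normal surface, given locally over $\bP^1$ by a ternary quadratic form $Q_t$, with bilinear form $b_t$. By adjunction, $h_v(\xi)\asymp\|x(\xi)\|_v$ uniformly in $t$. Here $x(\xi)$ is the quadratic parametrisation of the cone $Q_t=0$ for which the Leray form becomes $d\xi_0\wedge d\xi_1$. Up to an absolute constant,
\begin{equation}\label{eq:bilinear}
b_t(x(\xi),x(\xi'))=\det(Q_t)\det(\xi,\xi')^2.
\end{equation}
Indeed, this holds for $x_1x_3-x_2^2$, and it is preserved by scaling $Q_t$ and by linear changes of variables.

A bounded change of variables gives $Q_t=a_1x_1^2+a_2x_2^2+a_3x_3^2$ with $1\asymp|a_1|\geq|a_2|\geq|a_3|$. Here $|a_3|$ is bounded below by a power of $\prod_i\delta_{i,v}(t)$. We have $|a_2|\asymp1$, except near a fibre of type D. There the conic is a double line, and by normality the $2\times2$ minors vanish to order exactly one. So $|a_2|\asymp\delta_{i,v}(t)$.

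Factor $a_1x_1^2+a_2x_2^2=pp'$ over $\bar k_v$. A zero $x$ of $Q_t$ with $\|x\|_v\asymp1$ has $|pp'|\ll|a_3|$. Sort these zeros by the dyadic size of $\max(|p|,|p'|,|a_3|^{1/2})$, and by which of $|p|,|p'|$ is larger. There are $O(1+|\log|a_3||)$ classes, and $|b_t(x,x')|\ll|a_3|$ within a class. By \eqref{eq:bilinear}, two vectors in one class with $h_v\asymp1$ have $|\det(\xi,\xi')|\ll|a_2|^{-1/2}$. Taking as a basis a pair with nearly maximal determinant, we find $g_v\in\mathrm{GL}_2(k_v)$ with $|\det g_v|^{-1}\ll|a_2|^{-1/2}$ and $\|g_v\xi\|_v^2\ll h_v(\xi)$ on the class.

Now fix a class at each $v\in S$, and apply \eqref{eq:cellheight} and Lemma \ref{lem:lattice}(i). The number of classes times $\prod_v|a_2|_v^{-1/2}$ is $O(w(t))$. So there are $O(w(t)(1+\nu(\fc)B/H(t)^2))$ points, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:moments}
Let $\fn(t)=(\fn_i(t))_i$, viewed as an ideal of $\prod K_i$. Let $\fm(t)^2$ be its largest square divisor supported on the fibres of type D. For fixed $C$ and $R\geq1$,
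$$\sum_{H(t)\leq R}d(\fn(t))^CN\fm(t)\ll R^2(\log2R)^{O_C(1)}.$$
\end{lemma}

\begin{proof}
Every ideal $\fb$ is a product of at most nine factors, each either prime or of norm at most $N\fb^{1/4}$. So it has a divisor $\fa$ with $N\fa\leq N\fb^{1/4}$ and $d(\fb)\ll d(\fa)^9$. Apply this to $\fb=\fn(t)/\fm(t)^2$. By \eqref{eq:four} we have $N(\fm^2\fa)\leq N(\fm^2)^{3/4}N\fn^{1/4}\ll R^2$. So Lemma \ref{lem:lattice}(i) shows that $O(R^2/N(\fm^2\fa))$ values of $t$ satisfy $\fm^2\fa\mid\fn(t)$. Summing over $\fm$ and $\fa$ gives the result.
\end{proof}

\section{Initial reductions}

\subsection{Three propositions}

For functions $\varphi$ on $X(k_S)$ and $\psi$ on $(\Pic X)^\vee_\R$, define
\begin{align*}
m_B(\varphi,\psi)&=\frac1{B(\log B)^{\rho-1}}\sum_{x\in U(k)}\varphi(x)\,\omega\Big(\frac{H(x)}B\Big)\psi\Big(\frac{\bh(x)}{\log B}\Big),\\
m(\varphi,\psi)&=\beta(X)\,\tau^S\int_0^\infty\omega\int_{X(k_S)^{\Br}}\varphi\,d\tau_S\int_\calN\psi\,dy.
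\end{align*}
In the next two propositions $\varphi$ is Lipschitz, and $\psi$ is continuous with compact support in the interior of the cone over $\calN$.

\begin{prop}[The quadric case]\label{prop:Q}
In case \textup{(Q)}, if $\varphi$ vanishes near the negative curves at each place of $S$, then $m_B(\varphi,\psi)\to m(\varphi,\psi)$. If $\varphi\geq0$ is only assumed to vanish near $E$, then $\limsup|m_B(\varphi,\psi)|\ll\int\varphi\,d\tau_S$, with a constant independent of $\varphi$.
\end{prop}

\begin{prop}[The conic case]\label{prop:C}
In case \textup{(C)}, if $\varphi$ vanishes near the singular fibres of $\pi$ at each place of $S$, and $2y(F)<y(-K_X)$ on the support of $\psi$, then $m_B(\varphi,\psi)\to m(\varphi,\psi)$.
\end{prop}

The third proposition concerns the sum over the base. Let $I$ index the non-split fibres, and let $\chi_i$ correspond to $K_i(\sqrt{a_i})$. For $J\subset I$, reciprocity gives
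\begin{equation}\label{eq:chiJ}
\prod_{i\in J}\chi_i(\fn_i(t))=\chi_J(\xi):=\prod_{i\in J}\ \prod_{v'\mid S}(a_i,L_i(\xi))_{v'},
\end{equation}
where $v'$ runs over the places of $K_i$ above $S$. Let $\fB$ be the group of those $J$ for which $\prod_{i\in J}N_{K_i/k}(a_i)$ is a square. For $J\in\fB$, the function $\chi_J$ descends to $\bP^1(k_S)$. For $J\notin\fB$, it transforms by a non-trivial character under the scalars of norm one in $k_S^\times$, because $\calO_S$ is principal. Put
$$\Pi=\Big\{\lambda\in\R_{\geq0}^\calE:\ \sum_{E\text{ over }P_i}m_E\lambda_E\leq f_i\text{ for all }i\Big\}.$$

\begin{prop}[The sum over the base]\label{prop:base}
In case \textup{(C)}, let $W=W_0w$ with $W_0$ continuous on $\bP^1(k_S)$, and let $\psi$ be continuous on $\R^\calE$. As $T\to\infty$,
\begin{multline*}
\sum_{t\in\bP^1(k)}W(t)\,\omega\Big(\frac{H(t)^2}{T^2}\Big)\sum_{\fc\text{ over }t}\sigma(\fc)\,\psi\Big(\frac{\lambda(\fc)}{\log T}\Big)\\
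=\Big(c_k\fS\int_0^\infty\omega\int_{\bP^1(k_S)}W\sum_{J\in\fB}\chi_J\,d\tau_{\bP^1}\int_\Pi\psi\,d\lambda+o(1)\Big)T^2(\log T)^{\rho-2},
\end{multline*}
where $\fS=\tau^S/(4c_k^2)$. The same holds for $\sigma^+$, with a different constant in place of $\fS$.
\end{prop}

\subsection{Proof of Theorem \ref{thm:main}}\label{subsec:proof}

We first show that
\begin{equation}\label{eq:upper}
\#\{x\in U(k):H(x)\leq B\}\ll B(\log2B)^{\rho-1}.
\end{equation}
In case (Q), sum Lemma \ref{lem:upperQ} over $\fd$ with $N\fd\ll B$ and over dyadic $\Delta_v$. In case (C), let $\pi,\pi'$ be the two fibrations. On $U(k)$ we have $H(\pi(x))H(\pi'(x))\ll H(x)$. So $H(t)^2\ll B$ for at least one of the fibrations. We sum Lemma \ref{lem:upperC} by means of Proposition \ref{prop:base} for $\sigma^+$. The proof of that proposition will not use \eqref{eq:upper}, so we may use \eqref{eq:upper} when proving Propositions \ref{prop:Q} and \ref{prop:C}.

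View $m_B$ and $m$ as measures on $X(k_S)\times(\Pic X)^\vee_\R$. The points counted by $m_B$ have $\bh(x)/\log B$ within $o(1)$ of $\calN$. Propositions \ref{prop:Q} and \ref{prop:C} give convergence on an open set of full $m$-measure. In case (C), this is because $y(F)+y(F')\leq1$ on $\calN$, while $y(F)$ and $y(F')$ are not constant there. It remains to show that no mass escapes from this open set.

In case (Q), Lemma \ref{lem:upperQ} shows that points with $\delta(x)$ small carry little mass. For the others, $\bh(x)(E_i)=\log N\fd_i(x)+O(1)$, so the same lemma disposes of a thin neighbourhood of the boundary of $\calN$. The second part of Proposition \ref{prop:Q} then disposes of thin neighbourhoods of the remaining negative curves.

In case (C), consider the points with $H(t)^2\ll B$ for one of the fibrations. Apply Lemma \ref{lem:upperC} and Proposition \ref{prop:base} with $W_0$ supported where $\delta(t)$ is small. Since $w$ is integrable, these points carry little mass. For the others, $\bh(x)/\log B=y_\fc+o(1)$, where $\fc$ is the cell of $x$ and $y_\fc$ is defined by
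\begin{equation}\label{eq:yc}
y_\fc(-K_X)=1,\qquad y_\fc(F)=\frac{\log H(t)}{\log B},\qquad y_\fc(E)=\frac{\lambda_E(\fc)}{\log B}\quad(E\in\calE).
\end{equation}
The limit in Proposition \ref{prop:base} is absolutely continuous in these coordinates. So thin neighbourhoods of the boundary of $\calN$ and of the wall $y(F)=1/2$ carry little mass.

Thus $m_B\to m$. Approximating the indicator function of $(0,1]$ by functions $\omega$, and using \eqref{eq:upper} near zero, gives the theorem for our fixed metric and for $\varphi$ defined on $X(k_S)$. Since $S$ is arbitrarily large, it follows for all continuous $\varphi$. Any other adelic metric multiplies $H$, and divides $\tau$, by one positive continuous function on $X(\A_k)$. So the general case follows, as in \cite[Proposition 3.3]{Peyre}.\qed

\subsection{Proof of Corollary \ref{cor:main}}

Only Ch\^atelet surfaces with $\rho=2$ remain. Woo \cite[Theorem 1.3]{Woo} proves that a Ch\^atelet surface over $\Q$ has $(c+o(1))B(\log B)^{\rho-1}$ rational points of height at most $B$, for a particular anticanonical height. The constant $c$ is positive if there is a rational point. When $\rho=2$, no negative curve is defined over $\Q$, so these curves contain only finitely many rational points.\qed

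\section{The quadric case}

We prove Proposition \ref{prop:Q}, with the notation of \S\ref{sec:upper}. Let $y_\fd$ be the vector with $y_\fd(-K_X)=1$ and $y_\fd(E_i)=\log N\fd_i/\log B$. By \eqref{eq:upper}, we may replace $\bh(x)/\log B$ by $y_{\fd(x)}$. By \eqref{eq:blowup} and M\"obius inversion, we must then evaluate
$$\sum_\fd\psi(y_\fd)\sum_\fq\mu(\fq)\,\mathcal S(\fd,\fq),\qquad\mathcal S(\fd,\fq)=\sum_{\fd\fq\mid\fd(x)}\varphi(x)\,\omega\Big(\frac{H_Y(x)\delta(x)}{BD}\Big),$$
where $D=N\fd$. We write $Q=N\fq$. For the second assertion of the proposition we keep only $\fq=1$, which gives an upper bound.

The class $-K_X-E=2(M-E)$ lies in the effective cone. So does $M-2E_i$ when $Z_i$ is rational, being the class of the two lines through $Z_i$. Choose $\eta>0$ such that $y$ is at least $20\eta$ on these classes throughout the support of $\psi$. Then $D\leq B^{1-20\eta}$.

A point counted with $Q>B^\eta$ lies in $U$ and has $H(x)\ll B^{1-\eta}$. It is counted $O(B^\varepsilon)$ times, so these terms are negligible by \eqref{eq:upper}.

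Let $Q\leq B^\eta$ and $\fe=\fd\fq$. Scale the lattice of $\fe$ by a scalar of norm $(BD)^{-1/2}$. If $z$ is a shortest vector before scaling, the scaled lattice has
\begin{equation}\label{eq:Aell}
A=\frac B{DQ^2}\geq B^{18\eta},\qquad A\ell=\frac{A^{1/2}\|z\|}{N\fe}=\frac{(BD)^{1/2}\|z\|}{N\fe^2}.
\end{equation}
When $A\ell\geq B^\eta$, Lemma \ref{lem:lattice}(ii), \eqref{eq:polar} and \eqref{eq:blowup} give
\begin{equation}\label{eq:Qmain}
\mathcal S(\fd,\fq)=c_{k'}BD\,\varrho(\fe)\int_0^\infty\omega\int\varphi\,d\tau_S+O(AB^{\varepsilon-c_0\eta}),
\end{equation}
where $\varrho(\fe)$ is the density of the residue class. The errors sum to $O(B^{1+2\varepsilon-c_0\eta})$.

Suppose that $A\ell<B^\eta$, so that $\|z\|<B^{-8\eta}N\fe$. Write $z=bz_0$, with $z_0$ primitive and representing $x_0\in Y(k)$. If $x_0=Z_i$, the last assertion of Lemma \ref{lem:dichotomy} shows that $Nb\geq(N\fe/N\fe_i)^2$. Then \eqref{eq:Aell} gives
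$$A\ell\geq\frac{(BD)^{1/2}}{Q^2N\fd_i^2}=\frac{B^{y_\fd(M-2E_i)}}{Q^2}\geq B^{18\eta},$$
a contradiction. So $x_0\notin Z$. Let $\fe_0=\gcd(\fe,\fd(x_0))$. Comparing valuations at each prime gives $Nb\geq N\fe/N\fe_0$. Hence $H_Y(x_0)^{1/2}<B^{-8\eta}N\fe_0$, and by \eqref{eq:ME} the point $x_0$ lies on a $(-2)$-curve.

The $(-2)$-curves map to conics, or to lines of $\bar Y$, which are not defined over $k$. So they contain $O(R)$ rational points with $H_Y^{1/2}\leq R$. We count the possible $\fe$ with $N\fe\asymp R$ by choosing first $\fe/\fe_0$, then $x_0$, and then $\fe_0\mid\fd(x_0)$. There are $O(RB^{\varepsilon-8\eta})$ of them. For each, both $\mathcal S(\fd,\fq)$ and the main term in \eqref{eq:Qmain} are $O(A)=O(B/R)$. These terms are therefore negligible.

We may now sum the main terms over all $\fq$. By \eqref{eq:blowup},
$$D\sum_\fq\mu(\fq)\varrho(\fd\fq)=\prod_{v\notin S}\frac{\tau_v\{x:\fd(x)=\fd\text{ at }v\}}{\tau_{Y,v}(Y(k_v))}.$$
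The Dirichlet series of this function of $\fd$ is $G(s)\prod_i\zeta_{K_i,S}(1+s_i)$, where $G$ converges absolutely near $0$. We have $\tau_{Y,v}(Y(k_v))=\zeta_{k',v}(1)/\zeta_{k',v}(2)$ and $L(s,\Pic\bar X)=\zeta_{k'}(s)\prod_i\zeta_{K_i}(s)$. Hence $c_{k'}G(0)\prod_i\zeta^*_{K_i,S}(1)=\tau^S/2$, and
$$m_B(\varphi,\psi)\longrightarrow\frac{\tau^S}2\int_0^\infty\omega\int\varphi\,d\tau_S\int_\calN\psi\prod_idy(E_i).$$
The classes $-K_X$ and $E_i$ span a subgroup of index two in $\Pic X$, so $\prod_idy(E_i)=2\,dy$. Since $X$ is $k$-rational, $\Br X=\Br k$. This proves the first assertion. The terms with $\fq=1$ give the second.\qed

\section{Counting on the fibres}

Let $\varphi$ and $\psi$ be as in Proposition \ref{prop:C}, and put $W(t)=\int_{X_t(k_S)}\varphi\,d\tau_{t,S}$. This function is continuous and vanishes where $\delta(t)$ is small.

\begin{lemma}\label{lem:fibres}
As $B\to\infty$,
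$$m_B(\varphi,\psi)=\frac{c_k\int\omega}{(\log B)^{\rho-1}}\sum_{t\in\bP^1(k)}\frac{W(t)}{H(t)^2}\sum_{\fc\text{ over }t}\sigma(\fc)\psi(y_\fc)+o(1).$$
\end{lemma}

\begin{proof}
By \eqref{eq:upper}, we may replace $\bh(x)/\log B$ by $y_\fc$. Choose $\eta>0$ such that $\psi(y_\fc)\neq0$ implies
$$y_\fc(F)\geq4\eta,\qquad1-2y_\fc(F)\geq4\eta,\qquad y_\fc(C)\geq4\eta$$
for every negative curve $C$ defined over $k$. The other negative curves contain finitely many rational points, which we may ignore because $H(t)\geq B^{4\eta}$. A point on a negative section $C$ has $\bh(x)(C)\leq O(1)$. So the condition $x\in U$ is automatic for the points that we count.

Fix $t$ and $\fc$ with $\psi(y_\fc)\neq0$, and with $X_t(k_S)$ meeting the support of $\varphi$. Then $X_t$ is everywhere locally soluble, so it is isomorphic to $\bP^1$. Choose coordinates as in \eqref{eq:cellheight}. At the places of $S$, our fibres vary in a compact, locally trivial family of smooth conics. So there is $g\in\mathrm{GL}_2(k_S)$ with
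$$\prod_{v\in S}h_v(\xi)=|\det g|_S^{-1}h^0(g\xi),$$
where $h^0\asymp\|\cdot\|^2$, and where $h^0$ and $\varphi([g^{-1}\cdot])$ are uniformly Lipschitz. Multiplying $g$ by a scalar, we arrange that $\Lambda=g\calO_S^2$ has
$$A=\nu(\fc)B/H(t)^2\geq B^{4\eta}.$$
Then \eqref{eq:cellheight} reads $H([\xi])\leq Bh^0(g\xi)$, with equality on $\fc$.

If $A\ell\geq B^\eta$, then Lemma \ref{lem:lattice}(ii) and \eqref{eq:polar} give
$$\sum_{x\in\fc\cap X_t(k)}\varphi(x)\,\omega\Big(\frac{H(x)}B\Big)=c_k\sigma(\fc)W(t)\frac B{H(t)^2}\int\omega+O(AB^{\varepsilon-c_0\eta}).$$
The sum of $A$ over all cells is $O(B^{1+\varepsilon})$ by Proposition \ref{prop:base}, so these errors are negligible.

Suppose that $A\ell<B^\eta$. The count and the main term are both $O(A)$. Let $g\bb$ be a shortest vector of $\Lambda$. The point $x_0=[\bb]\in X_t(k)$ need not lie in $\fc$, but it satisfies
$$H(x_0)\ll B\ell^2\leq B^{1+2\eta}/A^2.$$
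Each $x_0$ arises from $O(B^\varepsilon)$ cells. By \eqref{eq:upper}, the cells with $x_0\in U$ and with $A$ in a dyadic range contribute $O(B^{1+2\eta+\varepsilon}/A)=O(B^{1-2\eta+\varepsilon})$.

It remains to show that $x_0$ cannot lie on a negative curve $C$. Such a curve would be a section defined over $k$. So, for suitable integers $a$ and $a_E$, the bundle $-K_X-aF$ has a rational section $s$ with divisor $2C+\sum_{E\in\calE}a_EE$. On $X_t$, this section is a multiple of the form $\det(\bb,\xi)^2$.

Choose an adelic point $([\xi_v])$ of $X_t$ as follows. For $v\in S$, take it at distance $\gg1$ from $C$. For $v\notin S$, take $\xi_v$ primitive, in the cell, and with reduction off $C$. This is possible because the points reducing to $C$ have measure $1/q$, which is less than the measure of the cell. By the product formula,
$$\exp\Big(-\sum_Ea_E\lambda_E(\fc)\Big)\ll\prod_v\|s([\xi_v])\|_v=\frac{H(t)^a\prod_v|\det(\bb,\xi_v)|_v^2}{B\,h^0(g\xi_S)}\ll\frac{H(t)^a(A\ell)^2}B.$$
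By \eqref{eq:yc}, this says that $A\ell\gg B^{y_\fc(C)}\geq B^{4\eta}$, a contradiction.
\end{proof}

\section{The sum over the base}\label{sec:base}

The proof of Proposition \ref{prop:base} occupies this section and the next two, and is completed in \S\ref{sec:constant}. By positivity we may assume that $W_0$ and $\psi$ are bounded and Lipschitz. Passing from $\sigma$ to $\sigma^+$ only changes the numbers $\kappa=1+O(1/q)$ in Lemma \ref{lem:cells}, so we treat both together. We write $\calL=\log T$.

\subsection{Expanding the local masses}

Call $P_i$ \emph{paired} if its fibre is non-split or has $n_i=2$. Put $r_i=1\star\chi_i$ if $P_i$ is paired, and $r_i=1$ otherwise.

Fix a prime $\fP$ of $K_i$ of degree one. Fix the contact orders $e'$ with the components outside $E_i^0$, and let $s=\sum m_Ge_G'$. Let $a$ be the total mass of the cells with these orders when $n=s$, and let $b_l$ be their total mass when $n=s+l$, for $l\geq1$. By Lemma \ref{lem:cells}, only $a$ can depend on $\mathrm{sgn}(t)$, and then $s\geq2$ and $n_i\geq4$. In that event we write $a\one_{n=s}$ as a non-negative combination of $q-1$ residue classes modulo $\fp^{s+1}$. We call these \emph{exact classes}, and we replace $a$ by $0$ below.

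Consider the quotient
$$\Big(a+\sum_{l\geq1}b_lz^l\Big)\Big/\sum_{l\geq0}r_i(\fP^l)z^l.$$
If $n_i\geq3$, then $b_l=b$ does not depend on $l$, and the quotient is
$$a+(b-a)z,\qquad a(1-z)^2+bz(1-z),\qquad\text{or}\qquad a(1-z^2).$$
The three cases are: $P_i$ unpaired; $P_i$ paired with $\chi_i(\fP)=1$; and $P_i$ paired with $\chi_i(\fP)=-1$, in which case $b=0$. The coefficients are $O(\nu(e'))$. When $e'=0$, the constant coefficient is $1$ and the linear one is $O(1/q)$.

If $n_i=2$, we sum over both contact orders and take $s=0$. The quotient is then $1+O(1/q)z+O(1/q)z^2$. For a split fibre we record the two orders with variables $z_1,z_2$. The generating function is symmetric and has the form
$$\frac{1+O(1/q)z_1+O(1/q)z_2+O(1/q)z_1z_2}{(1-z_1)(1-z_2)}.$$

A monomial $z^j$ in the quotient stands for the function $\one_{n\geq s+j}\,r_i(\fP^{n-s-j})$. Multiplying over all $\fP$, we obtain a combination of the functions $r_i(\fn_i(t)/\fs_i)$ with $\fs_i\mid\fn_i(t)$. Here $\fs_i=\prod\fP^{s+j}$, with $j=0$ for exact classes. For a non-split fibre, $s+j$ is even at inert primes, so $\chi_i(\fs_i)=1$.

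Fix a decreasing Lipschitz function $u$ with $u(x)+u(1/x)=1$ and $u=1$ on $(0,1/2]$. For paired $P_i$ we use
$$r_i(\fb)=(1+\chi_i(\fb))\sum_{\fd_i\mid\fb}\chi_i(\fd_i)\,u(N\fd_i^2/N\fb).$$
For unpaired $P_i$ we put $\fd_i=1$.

A \emph{term} $\gamma$ consists of all the local choices above, together with the $\fd_i$. We omit terms whose conditions on $t$ are inconsistent. A term determines a coefficient $c(\gamma)$, which includes $\prod\chi_i(\fd_i)$, and a vector $\lambda(\gamma)\in\R^\calE$. It also determines a single residue class for $t$, given by $\fs_i\fd_i\mid\fn_i(t)$ and the exact classes. Let $D=\prod D_i$ be the norm of its modulus and let $\varrho(\gamma)$ be its density. Using \eqref{eq:chiJ}, we arrive at the identity
\begin{equation}\label{eq:expansion}
\sum_{\fc\text{ over }t}\sigma(\fc)\,\psi\Big(\frac{\lambda(\fc)}\calL\Big)=\sum_{J\subset I}\chi_J\sum_{\gamma\ni t}c(\gamma)\,u_\gamma\,\Psi(\lambda(\gamma)),
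\end{equation}
where
$$u_\gamma=\prod_iu\Big(\frac{N\fs_i}{2N\fn_i}\Big)\prod_{i\text{ paired}}u\Big(\frac{N\fs_iN\fd_i^2}{N\fn_i}\Big).$$
The first product equals $1$ when $t\in\gamma$. For a split fibre with $n_i=2$, the smaller divisor may belong to either component. Accordingly $\Psi(\lambda)$ is the sum of $\psi(\lambda'/\calL)$ over all ways of obtaining $\lambda'$ from $\lambda$ by the substitutions $\lambda_E\mapsto\log N\fn_i-\lambda_E$ at such fibres.

The functions $u_\gamma$ and $\Psi$ depend on $t$ only through $N\fn_i=\delta_i(t)H(t)^{f_i}$, so they extend to $k_S^2$. We only consider terms for which $u_\gamma\neq0$ somewhere with $H(t)\asymp T$.

Put $\vartheta_i=\min(n_i-1,3)/2$, so that $\sum f_i\vartheta_i\leq2$ by \eqref{eq:four}. Let $Q=\prod_{n_i=2}N\fs_i$. Since $s+1\leq3s/2$ for exact classes, we have, wherever $u_\gamma\neq0$,
\begin{equation}\label{eq:Di}
D_i\ll\begin{cases}(N\fn_i)^{\vartheta_i}(N\fs_i)^{1/2},&n_i=2,\\(N\fn_i)^{\vartheta_i}(N\fs_i/N\fn_i)^{1/2},&n_i\geq3,\end{cases}\qquad D\ll T^2Q^{1/2}\prod_i\delta_i^{\vartheta_i}.
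\end{equation}

\subsection{Sums over terms}

Define the \emph{size} of a set of terms to be $\sum|c(\gamma)|Q^{1/2}/D$. Let $k_E$ be the field of constants of $E\in\calE$.

\begin{lemma}\label{lem:terms}
\textup{(i)} There is a constant $\fS$ such that, for fixed $\delta_i>0$ and $H\asymp T$,
$$\sum_\gamma c(\gamma)\varrho(\gamma)u_\gamma\Psi(\lambda(\gamma))=\Big(\fS\int_\Pi\psi+o(1)\Big)\calL^{\rho-2}.$$
The sum is $O(\calL^{\rho-2})$ uniformly in the $\delta_i$.

\textup{(ii)} Fix $i$, and fix the $\lambda_E$ for $E$ over $P_i$. The corresponding sum over terms supported on the other fibres, and coprime to a given ideal of norm $O(T^2)$, is $O(\calL^{\rho-2-\rho_i+\varepsilon})$. This also holds with $1/D$ in place of $\varrho(\gamma)$.

\textup{(iii)} The set of all terms has size $\calL^{O(1)}$. This remains true with extra factors $Q^{1/10}$ and a fixed power of the number of divisors of the modulus.

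\textup{(iv)} Let $\Xi$ be a fixed power of $\calL$. If $n_i\geq3$, the terms supported over $P_i$ with $N\fs_i>T^{f_i}/\Xi$ have size $O(\calL^{\rho_i-1+\varepsilon})$. The terms with $D>T^2/\Xi$ have size $O(\calL^{\rho-3+\varepsilon})$.
\end{lemma}

\begin{proof}
Form the Dirichlet series of $c(\gamma)\varrho(\gamma)$, with one variable for each of $\lambda_E$, $\log N\fs_i$ and $\log N\fd_i$. It is an Euler product. At $\fP$ there are two kinds of local terms of order $1/q$:
\begin{itemize}
\item $e'$ is $1$ on a single Frobenius-fixed component, $j=0$ and $\fP\nmid\fd_i$;
\item $s=j=0$ and $\fP\,\|\,\fd_i$.
\end{itemize}
The first kind has non-negative coefficients and total $1/q+O(1/q^2)$ for each component. The second has total $\chi_i(\fP)/q+O(1/q^2)$. In general, the local terms with data $e'$, $j$ and $\fP^l\|\fd_i$ contribute $O(q^{-\sum e'_G-j-l})$ in absolute value. There is an extra factor $1/q$ if $s=0$ and $j=1$, or if $n_i=2$ and $j>0$. So the remaining non-trivial terms contribute $O(q^{-7/5})$, even with the factor $Q^{3/5}$. This proves (iii).

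It also shows that the series is $G\prod_{E\in\calE}\zeta_{k_E,S}\prod_{i\in I}L_S(\cdot,\chi_i)$. Here each factor is evaluated at $1$ plus a linear form, and $G$ converges absolutely near $0$. So a sum over terms is an absolutely convergent combination of translates of a model sum. In the model, ideals $\fa_E$ of $k_E$ and ideals $\fd_i$, for $i\in I$, run freely with weights $1/N\fa_E$ and $\chi_i(\fd_i)/N\fd_i$. We have $\lambda_E=\log N\fa_E$ and $N\fs_i=\prod N\fa_E^{m_E}$, except that $\fs_i=1$ and $\fd_i=\fa_E$ for a split fibre with $n_i=2$.

The sum $\sum_\fd\chi_i(\fd)u(N\fd^2/x)/N\fd$ is bounded, and tends to $L_S(1,\chi_i)$ as $x\to\infty$. Dominated convergence now gives (i), with
\begin{equation}\label{eq:singular}
\fS=G(0)\prod_{E\in\calE}\zeta^*_{k_E,S}(1)\prod_{i\in I}L_S(1,\chi_i).
\end{equation}
For a split fibre with $n_i=2$, the cut-off confines $\lambda_E/\calL$ to $[0,f_i/2]$, and $\Psi$ restores the other half of the interval. The same argument gives (ii), since coprimality to $\fb$ costs a factor $\prod_{\fp\mid\fb}(1+O(1/q))\ll\calL^\varepsilon$.

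The model without characters bounds sizes. Suppose that $n_i\geq3$ and $N\fs_i>T^{f_i}/\calL^{O(1)}$. Then $\log N\fs_i$ and $\log N\fd_i$ each lie in an interval of length $O(\log\calL)$. So this fibre contributes $O(\calL^{\rho_i-1+\varepsilon})$, which is the first part of (iv).

For the second part, (iii) lets us assume that $Q\leq\calL^{O(1)}$. By \eqref{eq:Di}, the condition $D>T^2/\Xi$ then forces $N\fs_i>T^{f_i}/\calL^{O(1)}$ whenever $n_i\geq3$. It forces $N\fd_i>T^{f_i/2}/\calL^{O(1)}$ whenever $n_i=2$, and such a fibre contributes $O(\calL^\varepsilon)$. So the exponent of $\calL$ is $\sum_i\max(\rho_i-1,0)+\varepsilon$. This is at most $\rho-3+\varepsilon$, because some $\rho_i$ is positive.
\end{proof}

\begin{remark}\label{rem:barrier}
The last step is where we need $\rho\geq3$. For a Ch\^atelet surface with $\rho=2$, the terms with $D$ near $T^2$ are as large as the main term, and one needs cancellation among them. Over $\Q$, this comes from the twisted Hooley $\Delta$-function \cite{BTen,Woo}.
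\end{remark}

\subsection{Individual terms}

Consider a dyadic region $\delta_{i,v}(t)\asymp\Delta_{i,v}$, and put $\Delta_i=\prod_v\Delta_{i,v}$ and $\Delta=\prod_i\Delta_i$. By Lemma \ref{lem:lattice}(i), the region contains $O(1+\Delta T^2/D)$ points $t\in\gamma$ with $H(t)\ll T$. If $u_\gamma\ne0$ somewhere in the region, then \eqref{eq:Di} shows that this number is $O(T^2Q^{1/2}D^{-1}\prod\Delta_i^{\min(\vartheta_i,1)})$. Since $\vartheta_i\geq1$ in type D, we obtain
\begin{equation}\label{eq:trivial}
\sum_{t\in\gamma\text{ in the region}}w(t)u_\gamma\ll\Delta^{1/4}\,T^2Q^{1/2}/D.
\end{equation}
Let $\Theta$ be a large fixed power of $\calL$. By \eqref{eq:trivial} and Lemma \ref{lem:terms}(iii), the points with $\delta(t)<2/\Theta$ contribute $O(T^2/\calL)$. We therefore fix $J\subset I$ and set
$$\Phi_\gamma=W\,\omega(H^2/T^2)\,u(1/\Theta\delta)\,\chi_J\,u_\gamma\,\Psi(\lambda(\gamma)),$$
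$$\mathcal S(\gamma)=\sum_{t\in\gamma}\Phi_\gamma(t),\qquad\mathcal M(\gamma)=\frac{\varrho(\gamma)}{\zeta_S(2)}\int_{k_S^2/\calO_S^\times}\Phi_\gamma.$$
After scaling by $T$, the function $\Phi_\gamma$ is a weight with $\|\Phi_\gamma\|\ll\Theta^{O(1)}$. By \eqref{eq:trivial} and the integrability of $w$,
\begin{equation}\label{eq:trivial2}
|\mathcal S(\gamma)|+|\mathcal M(\gamma)|\ll T^2Q^{1/2}/D.
\end{equation}

Let $\Xi$ be a fixed power of $\calL$, large in terms of $\Theta$. Call $\gamma$ \emph{large} if $D>T^2/\Xi^4$. Call $\gamma$ \emph{large at $P_i$} if $P_i$ is a rational point and $N(\fs_i\fd_i)>T/\Xi$. Call all other terms \emph{small}.

\section{Level of distribution}

\begin{prop}\label{prop:level}
We have $\sum_{\gamma\textup{ small}}|c(\gamma)|\,|\mathcal S(\gamma)-\mathcal M(\gamma)|\ll T^2/\calL$.
\end{prop}

\begin{proof}
Let $\Lambda_\gamma$ be the lattice of $\gamma$, and let $\xi$ be a shortest vector. After scaling, $A=T^2/D$ and $A\ell=T\|\xi\|/D$. By Lemmas \ref{lem:lattice}(ii) and \ref{lem:terms}(iii), the terms with $A\ell\geq\Xi$ contribute $O(T^2\Theta^{O(1)}\Xi^{-c_0})$.

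For the others, $\|\xi\|<\Xi D/T$. Write $\xi=b\xi'$ with $\xi'$ primitive. Suppose that $[\xi']$ is one of the $P_i$. Then $b$ is divisible by the moduli coming from the other fibres, and by each prime carrying an exact class over $P_i$. So $Nb\geq D/N(\fs_i\fd_i)$, and $\gamma$ is large at $P_i$. This is excluded, so $t'=[\xi']$ has a smooth fibre.

We claim that for fixed $b$ and $t'$,
\begin{equation}\label{eq:pointwise}
\sum_{\gamma:\ b\xi'\in\Lambda_\gamma}|c(\gamma)|\ll\big(d(b)\,d(\fn(t'))\big)^{O(1)}Nb\,N\fm(t').
\end{equation}
Work at a prime $\fP$, and let $n$ and $l$ be the exponents of $\fn_i(t')$ and $b$. The modulus has exponent at most $n+l$, which leaves $(1+n+l)^{O(1)}$ choices apart from that of an exact class. The coefficients are $O(1)$ in type A and $O(q^{\lfloor s/2\rfloor})$ in type D. If $l=0$, at most one exact class occurs for each $s$. If $l\geq1$, up to $q$ of them occur, but then $s\leq n+l-1$. In all cases the power of $q$ in type D is at most $\lfloor n/2\rfloor+l$. This proves \eqref{eq:pointwise}.

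Restrict to $D\asymp D_0$ and put $R=\Xi D_0/T$. Summing \eqref{eq:pointwise} over $Nb\,H(t')\ll R$ with Lemma \ref{lem:moments} gives $\sum|c(\gamma)|\ll R^2\calL^{O(1)}$. By Lemma \ref{lem:lattice}(i), each of these terms has $|\mathcal S|+|\mathcal M|\ll\Theta T^2/D_0$. Their contribution is therefore
$$\ll\Theta\,\Xi^2D_0\,\calL^{O(1)}\ll T^2\,\Theta\,\Xi^{-2}\calL^{O(1)}.$$
Summing over dyadic $D_0$ completes the proof.
\end{proof}

\section{Large moduli}

\begin{prop}\label{prop:large}
The sums of $c(\gamma)\mathcal S(\gamma)$ and of $c(\gamma)\mathcal M(\gamma)$ over the terms that are not small are $O(T^2\calL^{\rho-3+\varepsilon})$.
\end{prop}

\begin{proof}
By \eqref{eq:trivial2}, we may add or remove any set of terms of size $O(\calL^{\rho-3+\varepsilon})$. By Lemma \ref{lem:terms}(iv), this applies to the large terms, which include those that are large at two points. It also applies to the terms that are large at a point with $n_i=2$, since these have $Q\gg T/\Xi^2$.

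So fix a rational $P_i$ with $n_i\geq3$, and consider the terms that are large at $P_i$. Here we must keep the cancellation from the characters of the other fibres. Write $\gamma=\gamma_i\gamma'$, with $\gamma_i$ supported over $P_i$ and $\gamma'$ supported elsewhere. We have $N\fs_i\gg T/\Xi^2$, so Lemma \ref{lem:terms}(iv) gives
\begin{equation}\label{eq:edge}
\sum_{\gamma_i}|c(\gamma_i)|/D_i\ll\calL^{\rho_i-1+\varepsilon}.
\end{equation}
For $\mathcal M$, we sum over $\gamma'$ inside the integral by Lemma \ref{lem:terms}(ii), and then use \eqref{eq:edge}. This gives the required bound.

For $\mathcal S$ we count in one variable. Choose coordinates in which $P_i$ is $\xi_1=0$. After inserting a partition of unity for $\calO_S^\times$, each of $\xi_0,\xi_1$ lies in a box of volume $O(T)$. Fix $\xi_1\neq0$. It must be a multiple of $\fs_i\fd_i$, have the prescribed valuation at the primes of the exact classes, and be coprime to the modulus of $\gamma'$. The conditions on $\xi_0$ are then that it is coprime to $\xi_1$ and lies in one residue class, to a modulus of norm $D'=D/N(\fs_i\fd_i)$.

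If $\gamma$ is not large, then $D'\leq T/\Xi^3$. M\"obius inversion and comparison with an integral give
$$\sum_{\xi_0}\Phi_\gamma(\xi_0,\xi_1)=\frac{p(\gamma_i,\xi_1)}{D'}\int_{k_S}\Phi_\gamma(\xi_0,\xi_1)\,d\xi_0+O\Big(d(\xi_1)\frac T{D'}\Theta^{O(1)}\Xi^{-c}\Big)$$
for some $c>0$. Here $p(\gamma_i,\xi_1)\leq1$ is the product of $1-1/q$ over the primes of $\xi_1$ that carry no exact class. It does not depend on $\gamma'$. By Lemma \ref{lem:terms}(iii), the errors sum to $O(T^2/\calL)$.

The integral of $w$ over the box for $\xi_0$ is $O(T(|\xi_1|_S/T)^{-3/4})$. A dyadic decomposition of the box for $\xi_1$ shows that
\begin{equation}\label{eq:line}
\sum_{0\neq\xi_1\in\fs_i\fd_i}\int w\,d\xi_0\ll\frac{T^2}{N(\fs_i\fd_i)}.
\end{equation}
So the main terms for one $\gamma$ total $O(T^2/D)$, and we may restore the large terms. Now sum over $\gamma'$ inside the integral, using Lemma \ref{lem:terms}(ii) with the ideal $(\xi_1)$. Then apply \eqref{eq:line} and \eqref{eq:edge}. The result is $O(T^2\calL^{\rho-2-\rho_i+\varepsilon}\calL^{\rho_i-1+\varepsilon})$, as required.
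\end{proof}

\section{Analysis of the leading constant}\label{sec:constant}

\subsection{Proof of Proposition \ref{prop:base}}

By \eqref{eq:expansion} and Propositions \ref{prop:level} and \ref{prop:large}, the sum in question is $\sum_{J\subset I}\sum_\gamma c(\gamma)\mathcal M(\gamma)+o(T^2\calL^{\rho-2})$. If $J\notin\fB$, then $\mathcal M(\gamma)=0$, because $\Phi_\gamma$ transforms by a non-trivial character of the scalars of norm one. If $J\in\fB$, we apply \eqref{eq:polar}, Lemma \ref{lem:terms}(i) and dominated convergence. This gives the stated formula, with $\fS$ as in \eqref{eq:singular}.

It remains to evaluate $\fS$ for the masses $\sigma$. At the origin, the Euler factor at $v$ of our Dirichlet series is the mean over $t\in\bP^1(k_v)$ of the total mass of the cells. Since $\tau_v=\int\tau_{t,v}\,d\tau_{\bP^1}$, this mean is $\tau_v(X(k_v))(1+1/q)^{-2}$.

As a Galois representation, $\Pic\bar X\otimes\Q$ is the sum of two trivial representations, the permutation representations of the $E\in\calE$, and the representations induced from $\chi_i$ for $i\in I$. Thus
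$$L(s,\Pic\bar X)=\zeta_k(s)^2\prod_{E\in\calE}\zeta_{k_E}(s)\prod_{i\in I}L(s,\chi_i).$$
Substituting in \eqref{eq:singular} gives
$$\fS=\frac{L^*_S(1,\Pic\bar X)}{\zeta_S^*(1)^2}\prod_{v\notin S}\frac{\tau_v(X(k_v))}{(1-q^{-2})^2L_v(1,\Pic\bar X)}=\frac{\tau^S}{4c_k^2}.\qed$$

\subsection{Proof of Proposition \ref{prop:C}}

For $J\in\fB$, put $\mathcal A_J=\sum_{i\in J}\mathrm{cores}_{K_i/k}(a_i,L_i(\xi)/\xi_1)\in\Br k(\bP^1)$. We use the standard description of the Brauer group of a conic bundle \cite[\S11.3]{CTS}. The classes $\pi^*\mathcal A_J$ lie in $\Br X$, and $J\mapsto\pi^*\mathcal A_J$ induces an isomorphism
$$\fB/\{\emptyset,I\}\cong\Br X/\Br k.$$
By \eqref{eq:chiJ}, $\chi_J(\pi(x))$ is the Brauer--Manin pairing of $x\in X(k_S)$ with $\pi^*\mathcal A_J$, written multiplicatively. Hence the function $W$ of Lemma \ref{lem:fibres} satisfies
$$\int_{\bP^1(k_S)}W\sum_{J\in\fB}\chi_J\,d\tau_{\bP^1}=\#\fB\int_{X(k_S)^{\Br}}\varphi\,d\tau_S.$$

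We insert Proposition \ref{prop:base} into Lemma \ref{lem:fibres} and integrate over $T$, noting that $d(T^2)/T^2=2\,d\log T$. Since $2c_k^2\fS=\tau^S/2$, we obtain
$$m_B(\varphi,\psi)\longrightarrow\frac{\#\fB}2\,\tau^S\int_0^\infty\omega\int_{X(k_S)^{\Br}}\varphi\,d\tau_S\int_\calN\psi\;dy(F)\prod_{E\in\calE}dy(E).$$
The last measure is $\iota\,dy$, where $\iota$ is the index in $\Pic X$ of the span of $-K_X$, $F$ and $\calE$. Since each $E_i^0$ has multiplicity one, $F$ and $\calE$ span all vertical classes. So $\iota=2$ if $\pi$ has a section over $k$, and $\iota=1$ otherwise.

If $I\neq\emptyset$, there is no section and $\#\fB=2\beta(X)$. If $I=\emptyset$, the Brauer class of the generic fibre is unramified on $\bP^1$, hence constant. It is zero because $X(k)\neq\emptyset$. So there is a section, and $\#\fB=\beta(X)=1$. In both cases $\iota\,\#\fB/2=\beta(X)$. This proves Proposition \ref{prop:C}, and completes the proof of Theorem \ref{thm:main}.\qed

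\begin{thebibliography}{99}

\bibitem{BT} V.~V. Batyrev and Yu. Tschinkel, Manin's conjecture for toric varieties, \emph{J. Algebraic Geom.} 7 (1998), 15--53.

\bibitem{BV} E. Bombieri and J. Vaaler, On Siegel's lemma, \emph{Invent. Math.} 73 (1983), 11--32.

\bibitem{BB2} R. de la Bret\`eche and T.~D. Browning, On Manin's conjecture for singular del Pezzo surfaces of degree four, II, \emph{Math. Proc. Cambridge Philos. Soc.} 143 (2007), 579--605.

\bibitem{BB4} R. de la Bret\`eche and T.~D. Browning, Manin's conjecture for quartic del Pezzo surfaces with a conic fibration, \emph{Duke Math. J.} 160 (2011), 1--69.

\bibitem{BBP} R. de la Bret\`eche, T.~D. Browning and E. Peyre, On Manin's conjecture for a family of Ch\^atelet surfaces, \emph{Ann. of Math.} 175 (2012), 297--343.

\bibitem{BTen} R. de la Bret\`eche and G. Tenenbaum, Sur la conjecture de Manin pour certaines surfaces de Ch\^atelet, \emph{J. Inst. Math. Jussieu} 12 (2013), 759--819.

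\bibitem{BrowningSurvey} T.~D. Browning, The Manin conjecture in dimension 2, arXiv:0704.1217.

\bibitem{BD} T.~D. Browning and U. Derenthal, Manin's conjecture for a quartic del Pezzo surface with $A_4$ singularity, \emph{Ann. Inst. Fourier} 59 (2009), 1231--1265.

\bibitem{BS} T.~D. Browning and E. Sofos, Counting rational points on quartic del Pezzo surfaces with a rational conic, \emph{Math. Ann.} 373 (2019), 977--1016.

\bibitem{CLT} A. Chambert-Loir and Yu. Tschinkel, On the distribution of points of bounded height on equivariant compactifications of vector groups, \emph{Invent. Math.} 148 (2002), 421--452.

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and A.~N. Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.

\bibitem{CorayTsfasman} D.~F. Coray and M.~A. Tsfasman, Arithmetic on singular Del Pezzo surfaces, \emph{Proc. London Math. Soc.} 57 (1988), 25--87.

\bibitem{Daniel} S. Daniel, On the divisor-sum problem for binary forms, \emph{J. Reine Angew. Math.} 507 (1999), 107--129.

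\bibitem{Derenthal} U. Derenthal, Counting integral points on universal torsors, \emph{Int. Math. Res. Not.} (2009), 2648--2699.

\bibitem{DF} U. Derenthal and C. Frei, Counting imaginary quadratic points via universal torsors, I and II, arXiv:1302.6151 and arXiv:1304.3352.

\bibitem{DJT} U. Derenthal, M. Joyce and Z. Teitler, The nef cone volume of generalized del Pezzo surfaces, \emph{Algebra Number Theory} 2 (2008), 157--182.

\bibitem{DP} U. Derenthal and M. Pieropan, The split torsor method for Manin's conjecture, arXiv:1907.09431.

\bibitem{DT} U. Derenthal and Yu. Tschinkel, Universal torsors over del Pezzo surfaces and rational points, in \emph{Equidistribution in number theory, an introduction}, Springer, 2007, 169--196.

\bibitem{Dolgachev} I.~V. Dolgachev, \emph{Classical algebraic geometry: a modern view}, Cambridge Univ. Press, 2012.

\bibitem{FMT} J. Franke, Yu.~I. Manin and Yu. Tschinkel, Rational points of bounded height on Fano varieties, \emph{Invent. Math.} 95 (1989), 421--435.

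\bibitem{FLS} C. Frei, D. Loughran and E. Sofos, Rational points of bounded height on general conic bundle surfaces, \emph{Proc. London Math. Soc.} 117 (2018), 407--440.

\bibitem{FP} C. Frei and M. Pieropan, O-minimality on twisted universal torsors and Manin's conjecture over number fields, arXiv:1312.6603.

\bibitem{HBL} D.~R. Heath-Brown and D. Loughran, Manin's conjecture for quintic del Pezzo surfaces with a conic bundle structure, arXiv:2506.02829.

\bibitem{LB1} P. Le Boudec, Manin's conjecture for two quartic del Pezzo surfaces with $3A_1$ and $A_1+A_2$ singularity types, \emph{Acta Arith.} 151 (2012), 109--163.

\bibitem{LB2} P. Le Boudec, Manin's conjecture for a quartic del Pezzo surface with $A_3$ singularity and four lines, \emph{Monatsh. Math.} 167 (2012), 481--502.

\bibitem{Loughran} D. Loughran, Manin's conjecture for a singular quartic del Pezzo surface, arXiv:1109.6253.

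\bibitem{Peyre} E. Peyre, Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano, \emph{Duke Math. J.} 79 (1995), 101--218.

\bibitem{PeyreAll} E. Peyre, Beyond heights: slopes and distribution of rational points, in \emph{Arakelov geometry and Diophantine applications}, Lecture Notes in Math. 2276, Springer, 2021.

\bibitem{Woo} K. Woo, On Manin's conjecture for Ch\^atelet surfaces, arXiv preprint, 2024.

\end{thebibliography}

\end{document}
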